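\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\T}{\mathbf{T}}
\newcommand{\lr}{\boldsymbol{\rho}}
\newcommand{\p}{\partial}
\newcommand{\Lb}{\underline{L}}
\newcommand{\sn}{\slashed{\nabla}}
\newcommand{\sD}{\slashed{\Delta}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tL}{\widetilde{L}^\infty}
\DeclareMathOperator{\dv}{div}
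\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Three-dimensional compressible Euler equations]{Rough solutions of the 3D compressible Euler equations: a short proof by spherical means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof that the 3D compressible Euler equations have a unique local solution when the initial velocity and logarithmic density lie in $H^s$ and the specific vorticity lies in $H^{s_0}$, $2<s_0<s$. The theorem is due to Q.~Wang. We prove it in the form given by Zhang and Andersson, which includes Strichartz estimates for the linear wave equation of the acoustic metric. We obtain these estimates from Kirchhoff's formula on the sound cones and an elementary bound for the overlap of two spheres. No wave packets, conformal energies or previously known Strichartz estimates are used.
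\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{Overview}
An isentropic gas in $\R^3$ with density $\rho>0$, velocity $v$ and pressure $p(\rho)=\rho^\gamma$, $\gamma>0$, is governed by
\begin{equation}\label{CEE}
\begin{cases}
\p_t\rho+\dv(\rho v)=0,\\
\p_tv+(v\cdot\nabla)v+\rho^{-1}\nabla p=0,\\
(\rho,v)|_{t=0}=(\rho_0,v_0).
\end{cases}
\end{equation}
Sobolev norms of a solution stay bounded as long as its gradient belongs to $L^1_tL^\infty_x$. For data in $H^s$ with $s\le\frac52$, this bound has to come from the dispersion of sound waves, which travel in a rough metric determined by the solution. Our purpose is to show that in three dimensions the required dispersion has an elementary proof.

\subsection{Background}
The theory of symmetric hyperbolic systems solves \eqref{CEE} in $H^s$ for $s>\frac52$; see Majda \cite{M}.

Irrotational flows obey a quasilinear wave equation. For such equations in three dimensions, Klainerman and Rodnianski \cite{KR1} reached $s>2+\frac{2-\sqrt3}{2}$. They used an observation of Klainerman \cite{K}: the light cones of a metric that itself solves a wave equation are smoother than expected. Smith and Tataru \cite{ST} obtained the range $s>2$ with a wave packet parametrix, and Q.~Wang \cite{W1} gave a second proof by the vector field method. This range is sharp by the examples of Lindblad \cite{L}.

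For flows with vorticity, Luk and Speck \cite{LS} wrote \eqref{CEE} as a wave-transport system. Disconzi, Luo, Mazzone and Speck \cite{DLMS} reached $s>2$ under a H\"older condition on the curl of the vorticity. Q.~Wang \cite{W2} required only that the vorticity lie in $H^{s_0}$, $2<s_0<s$. Both works rest on conformal energy estimates. Zhang and Andersson \cite{ZA} reproved Wang's theorem by the method of \cite{ST}. In \cite{AZ} they extended that method to variable entropy, to continuous dependence, and to vorticity in $H^2$. We do not treat these extensions.

\subsection{Motivation and contribution}
The vector field proofs control a whole foliation by cones, including its torsion and mass aspect function. The proof in \cite{ZA} rescales and localizes the data and controls a family of characteristic hypersurfaces. It then imports from \cite{ST} the results on superposition of wave packets, on matching initial data, and on counting overlaps. We replace these steps by the following ones.

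(i) We study one sound cone at a time, as a moving surface in Euclidean space. Its regularity follows from an ordinary differential equation for the mean curvature and the elliptic estimate on the round sphere.

(ii) On such a cone we prove Kirchhoff's formula with an error that is bounded \emph{pointwise} by the energy. The error therefore needs neither iteration nor an orthogonality argument.

(iii) The main term is the integral against a positive measure on a nearly round sphere. We estimate it by induction on the length of the time interval. The induction compares only spheres whose radii differ by much more than their deviation from roundness.

The proof works directly with large data. From the literature it takes only the classical theory of smooth solutions, the product rules listed in Section~\ref{sec:prelim}, and the $L^q$ estimate for the Laplacian on $\Sph$.

Several ideas are borrowed, although we prove what we use. The double curl identity in Lemma~\ref{lem:curl} is due to Wang \cite{W2}. Its form as a modified transport equation, and its use for traces on characteristic hypersurfaces, are due to Zhang and Andersson \cite{ZA}. The renormalization of the mean curvature, coupled with elliptic estimates, comes from \cite{K,KR1}. Kirchhoff formulas for variable coefficients go back to Sobolev \cite{So} and Choquet-Bruhat \cite{CB}. Klainerman and Rodnianski \cite{KR2} developed them for rough cones, and theirs is the closest precursor of (ii). Eardley and Moncrief \cite{EM} bounded integrals over a cone by the energy flux. The $L^2$ argument with overlapping spheres is that of Kolasa and Wolff \cite{KW}, and induction on scales is a standard device of harmonic analysis, see for instance \cite{Wo}. Testing the $L^2_tL^\infty_x$ norm along a curve, and the passage from $H^1$ to $H^r$ estimates, follow \cite{ST}. To our knowledge, the derivation of Strichartz estimates for a rough metric through (ii) and (iii) is new.

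\subsection{Quantities and notations}
\begin{definition}
Fix a constant $\bar\rho>0$. The logarithmic density, the vorticity, the specific vorticity and the speed of sound are
\[
\lr=\ln(\rho/\bar\rho),\qquad \omega=\curl v,\qquad \varpi=\rho^{-1}\omega,\qquad c=\sqrt{p'(\rho)}.
\]
We put $U=(\lr,v)$, $Y=\curl\varpi$ and $\T=\p_t+v\cdot\nabla$. We also write $v=v_++\eta$, where $\eta\in\dot H^1$ solves $-\Delta\eta=e^{\lr}Y$.
\end{definition}

\begin{definition}
The inverse acoustic metric is $g^{-1}=-\T\otimes\T+c^2\sum_i\p_i\otimes\p_i$, and
\begin{equation}\label{box}
\square_g:=g^{\alpha\beta}\p_\alpha\p_\beta=-\p_t^2-2v\cdot\nabla\p_t+g^{ik}\p_i\p_k=-\T\T+c^2\Delta+(\T v)\cdot\nabla .
\end{equation}
\end{definition}

We write $\p$ or $\nabla$ for the spatial gradient, and $d=(\p_t,\p)$. The symbol $F*F'$ is a bilinear expression with constant coefficients. The symbol $\cO(F_1,F_2,\dots)$ is a linear expression in the $F_i$ whose coefficients are smooth functions of $U$ and, on a cone, of the normal $n$. A function on $[0,T]\times\R^3$ is called \emph{smooth} if it lies in $C^\infty([0,T];H^m)$ for all $m$. In mixed norms such as $L^2L^\infty$ the time variable comes first.

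Let $\Delta_j$, $j\ge0$, be the inhomogeneous Littlewood--Paley operators, with $\Delta_j$ supported in $2^{j-1}\le|\xi|\le2^{j+1}$ for $j\ge1$. Let $S_j=\sum_{i\le j}\Delta_i$ and $\widetilde\Delta_j=\sum_{|i-j|\le2}\Delta_i$. For a sequence $(f_j)$ in a normed space $\mathcal X$ and a function $f$, set
\[
\|f_j\|_{\ell^2_m\mathcal X}^2=\sum_j4^{jm}\|f_j\|_{\mathcal X}^2,\qquad
\|f\|_{\tL H^m}=\|\Delta_jf\|_{\ell^2_mL^\infty L^2},\qquad
\|f\|_{C^m}=\sup_j2^{jm}\|\Delta_jf\|_{L^\infty}.
\]
Then $L^\infty H^{m+\epsilon}\subset\tL H^m\subset L^\infty H^m$ for $\epsilon>0$. On the sphere, $C^1$ and $C^2$ have their classical meaning. Given $s>s_0>2$, we fix $\sigma$, $\sigma'$ and $q$ such that
\begin{equation}\label{exps}
\delta_0:=s_0-2<\sigma<\sigma'<\min\{s-2,\ s_0-\tfrac32\},\qquad 2<q<\infty,\qquad \tfrac32\big(1-\tfrac2q\big)<\delta_0 .
\end{equation}
The constants in $\lesssim$ and $\simeq$ may depend on $s,s_0,\gamma,\bar\rho$, on the bound $M_0$ below, and on exponents such as $r,k,\epsilon$ in the statement at hand. They never depend on $T$ or on higher norms. The time $T_*\le1$ is decreased finitely many times, and depends only on $s,s_0,\gamma,\bar\rho,M_0$.

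\subsection{Statement of result}
The following is Theorem 1.2 of \cite{ZA}, the main theorem of that paper.

\begin{theorem}\label{main}
Let $s>s_0>2$ and $M_0>0$. There are $T_*,M_1>0$ such that, whenever
\begin{equation}\label{data}
\|v_0\|_{H^s}+\|\lr_0\|_{H^s}+\|\varpi_0\|_{H^{s_0}}\le M_0,
\end{equation}
the problem \eqref{CEE} has a unique solution with $(\lr,v)\in C([0,T_*];H^s)$. It has $\varpi\in C([0,T_*];H^{s_0})$, and the following hold on $[0,T_*]$.

$\mathrm{(1)}$ $\|v,\lr\|_{L^\infty H^s}+\|\varpi\|_{L^\infty H^{s_0}}\le M_1$.

$\mathrm{(2)}$ With $d$ standing for either $(\p_t,\p)$ or $(\T,\p)$,
\[
\|dv,d\lr,dv_+\|_{L^2L^\infty}+\|dv,d\lr,\p v_+\|_{L^2\dot B^{s_0-2}_{\infty,2}}\le M_1 .
\]

$\mathrm{(3)}$ Let $1\le r\le s_0+1$ and $t_0\in[0,T_*]$. The linear problem
\begin{equation}\label{linear}
\square_gf=\T G+B,\qquad f(t_0)=f_0,\qquad \T f(t_0)=f_1
\end{equation}
has a solution with $(f,\p_tf+G)\in C([0,T_*];H^r\times H^{r-1})$ such that, for every $k<r-1$,
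\begin{multline}\label{linest}
\|f\|_{L^\infty H^r}+\|\p_tf\|_{L^\infty H^{r-1}}+\|\langle\p\rangle^kf\|_{L^2L^\infty}\\
\lesssim\|f_0\|_{H^r}+\|f_1\|_{H^{r-1}}+\|G\|_{L^\infty H^{r-1}\cap L^1H^r}+\|B\|_{L^1H^{r-1}},
\end{multline}
provided the right side is finite.
\end{theorem}

\begin{remark}
The lower bound on the initial sound speed assumed in \cite{ZA} follows from \eqref{data}. The standing restriction $s<\frac52$ of that paper is not needed.
\end{remark}

\begin{remark}
In (3), $G$ is defined at every time and $L^\infty$ means the supremum. The solution is in $C^1([0,T_*];H^{r-1})$ exactly when $G$ is continuous in $H^{r-1}$, which is implicit in \cite{ZA}. As there, $\square_g$ is defined to be $g^{\alpha\beta}\p_\alpha\p_\beta$. The last term in \eqref{box} is omitted in \cite{ZA}.
\end{remark}

\subsection{A sketch of the proof}
Consider a smooth solution with $\|\p U\|_{L^2C^\sigma}\le1$. Energy estimates bound $U$ in $H^s$ and $\varpi$ in $H^{s_0}$. The same identities, integrated over the inside of a sound cone, bound one tangential derivative of $\p U$ and of $Y$ in $L^q$ of the cone. Since $W^{1,q}(\Sph)$ is an algebra, this is enough to integrate the equation for the mean curvature. We find that most sections $\Sigma_\tau$ at time distance $\ell$ from the vertex are round up to a relative error $\ell^{1/2}$ in $C^2$.

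Now let $\square_gf=0$. On the cone with vertex $(t,x)$, this is a transport equation for the transversal derivative $\Lb f$. Integrating it gives
\[
f(t,x)=-\frac1{\tau-t}\int_{\Sigma_\tau}A\,\Lb f\,dS+O\big((\tau-t)^{-1/2}\|df(\tau)\|_{L^2}\big),\qquad A\simeq1 .
\]
If $t$ ranges over an interval of length $\ell\simeq\tau-t$, the error is bounded in $L^2_tL^\infty_x$. The measures in the main term that belong to two vertices have inner product $O(|t-t'|^{-1})$ when $|t-t'|\ge\ell^{5/4}$. Closer pairs are handled by reading the formula from right to left. For the Strichartz constant $K(\ell)$ at frequency $\lambda$, on intervals of length $\ell$, this yields
\[
K(\ell)\lesssim K(\ell^{5/4})+\log^{1/2}(1/\ell).
\]
Sobolev's inequality gives $K(1/\lambda)\lesssim1$, so only a power of $\log\lambda$ is lost.

Finally, the wave equation for $\lr$ has a purely quadratic source. The Strichartz estimate therefore controls $d\lr$, and with it $\dv v$. Sobolev embedding controls $\curl v$, and the bootstrap closes.

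\subsection{Outline of the paper}
Sections~\ref{sec:prelim} and \ref{sec:energy} contain the equations, the energy estimates and a stability theorem. Sections~\ref{sec:smooth} and \ref{sec:boot} reduce Theorem~\ref{main} to a bootstrap statement. Section~\ref{sec:cones} treats the sound cones. Section~\ref{sec:str} derives all the Strichartz estimates from one basic inequality, which is proved in Section~\ref{sec:means}.

\section{Preliminaries: equations and commutator estimates}\label{sec:prelim}

\subsection{Formulations of \eqref{CEE}}
In terms of $U$ the system reads
\begin{equation}\label{euler}
\T\lr=-\dv v,\qquad \T v=-c^2\nabla\lr .
\end{equation}
In particular $dU=\cO(\p U)$. Taking the curl of the second equation, and using $\dv\omega=0$, we get
\begin{equation}\label{vort}
\p_t\omega+\curl(\omega\times v)=0,\qquad \T\varpi=\varpi\cdot\nabla v,\qquad \dv\varpi=-\varpi\cdot\nabla\lr .
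\end{equation}

\begin{lemma}\label{lem:wave}
A smooth solution satisfies $\square_g\lr=\cO(\p U*\p U)$ and $\square_gv=\cO(\p U*\p U,Y)$.
\end{lemma}
\begin{proof}
Apply $\T$ to \eqref{euler}. Modulo $\cO(\p U*\p U)$ we find $\T\T\lr=c^2\Delta\lr$ and $\T\T v=c^2\nabla\dv v=c^2\Delta v+c^2\curl\omega$. Since $\curl\omega=\rho Y+\nabla\lr\times\omega$, the claim follows from \eqref{box}.
\end{proof}

\begin{lemma}\label{lem:curl}
Let $E=2\p_a\lr\,\nabla\varpi^a-\nabla\lr\times Y$ and $W=\curl Y+E$. Then
\[
\T W=-2\nabla(\nabla\varpi^a\cdot\nabla v^a)+R,\qquad
R=\p v*\p^2\varpi+\p\varpi*\p\omega+\p\lr*(\p v*\p\varpi+\varpi*\p^2v).
\]
\end{lemma}
\begin{proof}
As $\omega\times\varpi=0$, we have $\varpi\cdot\nabla v=\varpi^a\nabla v^a$. So \eqref{vort} gives $\p_t\varpi+Y\times v+v^a\nabla\varpi^a=\varpi^a\nabla v^a$, whose curl is
\[
\T Y=2\nabla\varpi^a\times\nabla v^a+Y\cdot\nabla v-Y\dv v .
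\]
Take the curl again, and write $\equiv$ for equality modulo terms of the form $R$:
\begin{align*}
\T\curl Y&\equiv2\Delta v^a\,\nabla\varpi^a-2(\nabla\varpi^a\cdot\nabla)\nabla v^a+Y\cdot\nabla\omega-\nabla\dv v\times Y\\
&\equiv2\p_a(\dv v)\nabla\varpi^a-\nabla\dv v\times Y-2\nabla(\nabla\varpi^a\cdot\nabla v^a).
\end{align*}
Since $\T\nabla\lr=-\nabla\dv v+\p v*\p\lr$ and $\T\p\varpi=\p v*\p\varpi+\varpi*\p^2v$, the first two terms in the last line add up to $-\T E$, modulo terms of the form $R$.
\end{proof}

We shall use Duhamel's formula for the first order system
\begin{equation}\label{system}
\p_tu_1=u_2+F_1,\qquad \p_tu_2=-2v\cdot\nabla u_2+g^{ik}\p_i\p_ku_1+F_2 .
\end{equation}
If $\cS(t,\tau)$ maps $(f,\p_tf)(\tau)$ to $(f,\p_tf)(t)$ for solutions of $\square_gf=0$, the formula is
\begin{equation}\label{duhamel}
(u_1,u_2)(t)=\cS(t,t_0)(u_1,u_2)(t_0)+\int_{t_0}^t\cS(t,\tau)(F_1,F_2)(\tau)\,d\tau .
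\end{equation}

\subsection{Product and commutator estimates}
The following facts on $\R^3$ are standard; see \cite[Chapter 2]{BCD}. For $m\ge0$ and smooth $\Phi$,
\begin{align}
\|fh\|_{H^m}&\lesssim\|f\|_{H^{m_1}}\|h\|_{H^{m_2}}\qquad\text{if } m\le\min\{m_1,m_2\},\ m<m_1+m_2-\tfrac32,\label{P1}\\
\|fh\|_{H^m}&\lesssim\|f\|_{C^\sigma}\|h\|_{H^m}\qquad\text{if } m<\sigma,\label{P2}\\
\|fh\|_{H^m}&\lesssim\|f\|_{L^\infty}\|h\|_{H^m}+\|h\|_{L^\infty}\|f\|_{H^m},\label{P3}
\end{align}
and $\|\Phi(f)-\Phi(0)\|_{H^m}\le C(\|f\|_{L^\infty})\|f\|_{H^m}$. Also $H^m\subset C^{m-3/2}$, and $C^m$ is an algebra for $m>0$. By Cauchy--Schwarz on the Fourier side,
\begin{equation}\label{agmon}
\|h\|_{L^\infty}^2\lesssim\|\p h\|_{L^2}\|\p^2h\|_{L^2},\qquad h\in\dot H^1 .
\end{equation}

\begin{lemma}\label{lem:comm}
$\mathrm{(1)}$ If $P$ is convolution with $\lambda^3\psi(\lambda x)$, where $\psi$ is a Schwartz function, then
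\[
\|[P,a]\p h\|_{L^2}+\lambda^{-1}\|\p[P,a]\p h\|_{L^2}\lesssim\|\p a\|_{L^\infty}\|h\|_{L^2}.
\]

$\mathrm{(2)}$ Let $P_0=\Delta_0$. For $j\ge1$ let $P_j$ have symbol $\psi(2^{-j}\xi)$, with $\psi$ smooth and supported in $\frac12\le|\xi|\le2$. Then, for $m\ge0$,
\[
\|[P_j,a]\p h\|_{\ell^2_mL^2}\lesssim\|\p a\|_{C^\sigma}\|h\|_{H^m}+\|\widetilde\Delta_ja\,S_{j-5}\p h\|_{\ell^2_mL^2}.
\]
The last term can be omitted if $m<1+\sigma$.
\end{lemma}
\begin{proof}
(1) Integrate by parts in $\int\lambda^3\psi(\lambda(x-y))(a(y)-a(x))\p h(y)\,dy$ and use Young's inequality. For the derivative, use $\p[P,a]=[\p P,a]-(\p a)P$.

(2) Write $h=\sum_i\Delta_ih$, and apply (1) to the terms with $|i-j|\le4$. The other terms are annihilated by $P_j$. By the location of the frequencies they contribute
\[
P_j\big(\widetilde\Delta_ja\,S_{j-5}\p h\big)+\sum_{i\ge j+5}P_j\big(\widetilde\Delta_ia\,\Delta_i\p h\big).
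\]
Now $\|\widetilde\Delta_ia\|_{L^\infty}\lesssim2^{-i(1+\sigma)}\|\p a\|_{C^\sigma}$ for $i\ge5$. So the sum has $L^2$ norm $\lesssim2^{-j(m+\sigma)}\|\p a\|_{C^\sigma}\|h\|_{H^m}$. For the last assertion use also $\|S_{j-5}\p h\|_{L^2}\lesssim2^{j\max\{1-m,0\}}\|h\|_{H^m}$.
\end{proof}

\section{Energy estimates and stability}\label{sec:energy}

For $T\le1$, let $\cH(T)$ be the family of smooth solutions $U$ of \eqref{euler} on $[0,T]$ that satisfy \eqref{data} and
\begin{equation}\label{BA}
\|\beta\|_{L^2(0,T)}\le1,\qquad\text{where }\beta(t):=\|\p U(t)\|_{C^\sigma}.
\end{equation}

\subsection{Energy estimates}
Let $U\in\cH(T)$. Integrating \eqref{euler} along the flow of $\T$, first for $\lr$ and then for $v$, gives $|U|\lesssim1$. Hence $c\simeq1$ and $|dU|+|dg|\lesssim\beta$. For smooth $f$ put $\mathsf e=\frac12(|\T f|^2+c^2|\nabla f|^2)\simeq|df|^2$. Then
\begin{align}
\p_t(f^2)+\dv(f^2v)&=2f\,\T f+f^2\dv v,\label{id1}\\
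\p_t\mathsf e+\dv(\mathsf e\,v-c^2\,\T f\,\nabla f)&=-\T f\,\square_gf+O(\beta\mathsf e).\label{id2}
\end{align}
By Gronwall's inequality, on every subinterval containing $t_0$,
\begin{equation}\label{basic}
\|f\|_{L^\infty L^2}\lesssim\|f(t_0)\|_{L^2}+\|\T f\|_{L^1L^2},\qquad
\|df\|_{L^\infty L^2}\lesssim\|df(t_0)\|_{L^2}+\|\square_gf\|_{L^1L^2}.
\end{equation}

\begin{theorem}[Velocity and density]\label{thm:U}
If $U\in\cH(T)$ and $m\ge0$, then $\|U\|_{\tL H^m}\lesssim\|U(0)\|_{H^m}$.
\end{theorem}
\begin{proof}
Apply $\Delta_j$ to \eqref{euler} and differentiate $\int(c^2|\Delta_j\lr|^2+|\Delta_jv|^2)\,dx$. The top order terms cancel after an integration by parts, so
\[
\sup_{[0,t]}\|\Delta_jU\|_{L^2}\lesssim\|\Delta_jU(0)\|_{L^2}+\int_0^t\big(\|[\Delta_j,v]\p U\|_{L^2}+\|[\Delta_j,c^2]\p U\|_{L^2}\big)\,d\tau .
\]
By Lemma~\ref{lem:comm}(2) and $\|S_{j-5}\p U\|_{L^\infty}\lesssim\beta$, the commutators have $\ell^2_mL^2$ norm $\lesssim\beta\|U\|_{H^m}$. Sum in $j$ by Minkowski's inequality and apply Gronwall's inequality.
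\end{proof}

Taking $m=s$, we see that $U$ is bounded in $H^s\subset C^{\sigma'}$. Therefore
\begin{equation}\label{gbounds}
\|dU\|_{H^{s-1}}+\|\p g\|_{H^{s-1}}\lesssim1,\qquad \|dU\|_{C^\sigma}+\|\p g\|_{C^\sigma}\lesssim\beta .
\end{equation}

The operator $\cR=\p\curl(-\Delta)^{-1}$ has order zero and annihilates gradients. As $\dv Y=0$, it maps $\curl Y$ to $\p Y$. With $W$ and $E$ from Lemma~\ref{lem:curl}, define
\begin{equation}\label{Wj}
W_j:=\cR\Delta_jW=\Delta_j\p Y+\cR\Delta_jE,\qquad j\ge1 .
\end{equation}

\begin{theorem}[Vorticity]\label{thm:w}
If $T\le T_*$ and $U\in\cH(T)$, then
\[
\|\varpi\|_{\tL H^{s_0}}+\|E\|_{L^\infty H^{\delta_0+1/2}}+\|W_j\|_{\ell^2_{\delta_0}L^\infty L^2}+\|\T W_j\|_{\ell^2_{\delta_0}L^1L^2}\lesssim1 .
\]
\end{theorem}
\begin{proof}
Take all norms over $[0,t]$, and let $\Omega(t)=\|\varpi\|_{\tL H^{s_0}}$. By \eqref{P1} and \eqref{P2},
\[
\|\omega\|_{H^{s_0}}+\|E\|_{H^{\delta_0+1/2}}+\|W\|_{H^{\delta_0}}\lesssim\Omega,\qquad \|R\|_{H^{\delta_0}}\lesssim\beta\Omega+\Omega^2 .
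\]
Lemma~\ref{lem:curl} gives $\T W_j=\cR\Delta_jR-[\cR\Delta_j,v^a]\p_aW$. So Lemma~\ref{lem:comm}(2) and \eqref{basic} yield
\begin{equation}\label{Wbound}
\|W_j\|_{\ell^2_{\delta_0}L^\infty L^2}+\|\T W_j\|_{\ell^2_{\delta_0}L^1L^2}\lesssim1+T^{1/2}\Omega+T\Omega^2 .
\end{equation}
To recover $\varpi$, note that $\|\varpi\|_{L^2}\lesssim1$ by Theorem~\ref{thm:U}, and that for $j\ge1$
\[
\|\Delta_j\varpi\|_{L^2}\lesssim2^{-j}\|\Delta_j\dv\varpi\|_{L^2}+4^{-j}\big(\|W_j\|_{L^2}+\|\Delta_jE\|_{L^2}\big).
\]
Let $\epsilon=\min\{s-s_0,\frac14\}$. By \eqref{vort}, \eqref{P1} and interpolation,
\[
\|\dv\varpi\|_{H^{s_0-1+\epsilon}}+\|E\|_{H^{s_0-2+\epsilon}}\lesssim\|\varpi\|_{H^{s_0-1/4}}\lesssim\Omega^{1-\frac1{4s_0}} .
\]
Together with \eqref{Wbound} and Young's inequality, this gives $\Omega\le C(1+T^{1/2}\Omega+T\Omega^2)$. Since $\Omega$ is continuous and $\Omega(0)\lesssim1$, we get $\Omega\lesssim1$ if $T_*$ is small. The other bounds follow.
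\end{proof}

By Lemma~\ref{lem:wave}, \eqref{P1} and \eqref{P3}, we now also have
\begin{equation}\label{boxU}
\|\square_g\lr\|_{L^1H^{s-1}}+\|\square_gv\|_{L^1H^{s_0-1}}\lesssim1 .
\end{equation}

\subsection{Stability}
We use the relative energy of Dafermos \cite{D}, which requires a gradient bound for only one of the two solutions.

\begin{theorem}\label{thm:stab}
Let $U,\widetilde U\in C([0,T];H^2)$ solve \eqref{euler}, and let $\p v\in L^1L^\infty$. Then
\[
\|\widetilde U-U\|_{L^\infty L^2}\le C\|\widetilde U(0)-U(0)\|_{L^2},
\]
where $C$ depends only on $\gamma$, $\bar\rho$, $\|U,\widetilde U\|_{L^\infty L^\infty}$ and $\|\p v\|_{L^1L^\infty}$.
\end{theorem}
\begin{proof}
Both solutions lie in $C^1([0,T];H^1)$, which justifies the computation below. Choose $P$ with $P''(\rho)=p'(\rho)/\rho$. Put $u=\tilde v-v$, $h=P'(\tilde\rho)-P'(\rho)$ and
\[
\mathcal E_1=\int\tfrac12\tilde\rho|u|^2\,dx,\qquad \mathcal E_2=\int\big(P(\tilde\rho)-P(\rho)-P'(\rho)(\tilde\rho-\rho)\big)\,dx .
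\]
Then $\mathcal E_1+\mathcal E_2$ is comparable to $\|\widetilde U-U\|_{L^2}^2$. From \eqref{CEE},
\[
\dot{\mathcal E}_1=-\int\tilde\rho\,\big(u^iu^k\p_iv^k+u\cdot\nabla h\big),\qquad
\dot{\mathcal E}_2=\int\tilde\rho\,\tilde v\cdot\nabla h+(\tilde\rho-\rho)\big(v\cdot\nabla P'(\rho)+p'(\rho)\dv v\big).
\]
Since $\tilde\rho\nabla h+(\tilde\rho-\rho)\nabla P'(\rho)=\nabla(p(\tilde\rho)-p(\rho))$, the sum equals
\[
-\int\tilde\rho\,u^iu^k\p_iv^k-\int\big(p(\tilde\rho)-p(\rho)-p'(\rho)(\tilde\rho-\rho)\big)\dv v .
\]
This is at most $C\|\p v\|_{L^\infty}(\mathcal E_1+\mathcal E_2)$, and Gronwall's inequality applies.
\end{proof}

\section{Reduction to smooth initial data}\label{sec:smooth}

\begin{proposition}\label{prop:smooth}
If $U_0\in\bigcap_mH^m$ satisfies \eqref{data}, then there is a solution $U\in\cH(T_*)$ with $U(0)=U_0$. Moreover, for $1\le r<s+1$, $\epsilon>0$ and any time $t_0$, smooth solutions of $\square_gf=0$ satisfy
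\begin{equation}\label{Hr}
\|(f,\p_tf)\|_{L^\infty(H^r\times H^{r-1})}+\|df\|_{L^2C^{r-2-\epsilon}}\lesssim\|(f,\p_tf)(t_0)\|_{H^r\times H^{r-1}} .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main} by Proposition~\ref{prop:smooth}]
\textbf{Step 1: existence, uniqueness and (1).}
The data $S_\nu U_0$ have vorticity $S_\nu\omega_0$, and $\omega_0=\rho_0\varpi_0\in H^{s_0}$. So they satisfy \eqref{data} with a constant depending only on $M_0$. Let $U^\nu$ be the corresponding solutions. By Theorems~\ref{thm:U} and \ref{thm:stab} and interpolation, they converge in $C([0,T_*];H^2)$ to a solution $U$. Theorems~\ref{thm:U} and \ref{thm:w}, \eqref{BA} and Fatou's lemma give
\[
\|U\|_{\tL H^s}+\|\varpi\|_{\tL H^{s_0}}+\|\p U\|_{L^2C^\sigma}\lesssim1 .
\]
Thus the series $\sum\Delta_jU$ and $\sum\Delta_j\varpi$ converge uniformly in $t$, in $H^s$ and in $H^{s_0}$ respectively. Their terms are continuous in time, hence so are their sums. Uniqueness follows from Theorem~\ref{thm:stab}.

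\textbf{Step 2: proof of (2).}
By \eqref{euler}, $\p_tU$ and $\T U$ are also bounded in $L^2C^\sigma$, and $C^\sigma\subset L^\infty\cap\dot B^{s_0-2}_{\infty,2}$. It remains to treat $\eta$, which solves
\[
-\bar\rho\,\Delta\eta=\curl\omega-\nabla\lr\times\omega .
\]
We have $\omega\in L^\infty H^{s_0}$, $\p_t\lr\in L^\infty H^1$ and, by \eqref{vort}, $\p_t\omega\in L^\infty H^1$. So $\nabla\lr\times\omega$ and its time derivative are bounded in $L^1\cap L^2\subset\dot H^{-1}$. The right side is therefore bounded in $\dot H^{-1}\cap H^{s_0-1}$, and its time derivative in $\dot H^{-1}\cap L^2$. Hence $\p\eta$ is bounded in $H^{s_0}\subset C^\sigma$, and $\p_t\eta$ is bounded in $L^\infty$ by \eqref{agmon}.

\textbf{Step 3: proof of (3).}
Let $f^\nu$ solve $\square_{g^\nu}f^\nu=0$ with fixed Schwartz data at time $t_0$. By \eqref{Hr} with $r=2$, the function $\square_{g^\nu}(f^\nu-f^{\nu'})=(\square_{g^{\nu'}}-\square_{g^\nu})f^{\nu'}$ tends to zero in $L^\infty L^2$. By \eqref{basic}, \eqref{Hr} and interpolation, $(f^\nu,\p_tf^\nu)$ converges in $H^r\times H^{r-1}$ for each $r<s+1$, uniformly in $t$ and $t_0$. By density we obtain a strongly continuous solution operator $\cS(t,t_0)$ for the limit metric, and it satisfies \eqref{Hr}.

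Define $(f,u_2)$ by \eqref{duhamel}, with
\[
(f,u_2)(t_0)=\big(f_0,\ f_1-v(t_0)\cdot\nabla f_0+G(t_0)\big),\qquad (F_1,F_2)=(-G,\ v\cdot\nabla G-B).
\]
Then \eqref{system} says that $u_2=\p_tf+G$ and that $f$ solves \eqref{linear}. Multiplication by $v$ is bounded on $H^{r-1}$ by \eqref{P1}. Also $\|\langle\p\rangle^kf\|_{L^\infty}\lesssim\|f\|_{L^2}+\|\p f\|_{C^{r-2-\epsilon}}$ if $k<r-1-\epsilon$. So \eqref{linest} follows from \eqref{Hr} and Minkowski's inequality.
\end{proof}

\section{The bootstrap argument}\label{sec:boot}

\begin{proposition}\label{prop:boot}
If $T\le T_*$ and $U\in\cH(T)$, then \eqref{Hr} holds on $[0,T]$, and $\|\beta\|_{L^2(0,T)}\le\frac12$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:smooth} by Proposition~\ref{prop:boot}]
By the classical theory \cite[Chapter 2]{M}, there is a smooth solution on a maximal interval $[0,T_{\max})$, and its $H^3$ norm is unbounded if $T_{\max}<\infty$. The function $T\mapsto\|\beta\|_{L^2(0,T)}$ is continuous and vanishes at $0$. By Proposition~\ref{prop:boot} it takes no value in $(\frac12,1]$ while $T\le T_*$. So $U\in\cH(T)$ whenever $T\le T_*$ and $T<T_{\max}$. Theorem~\ref{thm:U} with $m=3$ then shows that $T_{\max}>T_*$.
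\end{proof}

It remains to prove Proposition~\ref{prop:boot}. From now on $T\le T_*$ and $U\in\cH(T)$.

\section{Regularity of the sound cones}\label{sec:cones}

Fix a vertex $(t_*,x_*)$, and let $v_*,c_*$ be the values of $v,c$ there. The sound ray with initial direction $\theta\in\Sph$ is the solution $(X,n)(t,\theta)\in\R^3\times\Sph$ of
\begin{equation}\label{rays}
\p_tX=v+cn,\qquad \p_tn=-\Pi(\nabla c+n_k\nabla v^k),\qquad (X,n)(t_*,\theta)=(x_*,\theta),
\end{equation}
where $\Pi=I-n\otimes n$. Let $\Sigma_t=X(t,\Sph)$. The cone $\Sigma$ is the union of the sets $\{t\}\times\Sigma_t$, with the measure $dS\,dt$. From \eqref{rays} and $n\cdot\p_\theta n=0$,
\[
\p_t(n\cdot\p_\theta X)=(n\cdot\nabla c+n_in_k\p_iv^k)\,(n\cdot\p_\theta X).
\]
Hence $n\cdot\p_\theta X=0$. The rescaled map
\[
\widehat X(t,\theta)=\frac{X(t,\theta)-x_*-(t-t_*)v_*}{c_*(t-t_*)}
\]
is $C^\infty$ on $[t_*,T]\times\Sph$, and $\widehat X(t_*,\theta)=\theta$. We call the cone \emph{regular up to time $t_1$} if $\|\widehat X(t,\theta)-\theta\|_{C^1(\Sph)}\le\varepsilon_0$ for $t_*\le t\le t_1$, where $\varepsilon_0$ is a small absolute constant. In that case $\theta\mapsto y=\widehat X/|\widehat X|$ is a diffeomorphism of $\Sph$ that is $C^1$ close to the identity. Consequently
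\begin{equation}\label{graph}
\Sigma_t=\big\{x_*+(t-t_*)v_*+c_*(t-t_*)e^{w(t,y)}y:\ y\in\Sph\big\},
\end{equation}
where $w$ is $C^\infty$ and $w(t_*,\cdot)=0$, and $n$ is the outward Euclidean unit normal of $\Sigma_t$.

\begin{proposition}\label{prop:cone}
Every cone is regular up to time $T$, and
\begin{equation}\label{round}
\int_{t_*}^T\Big(\frac{\|w(t)\|_{C^2(\Sph)}}{t-t_*}\Big)^2dt\lesssim1 .
\end{equation}
\end{proposition}

Let $\sn=\Pi\nabla$ and $\sD$ be the Euclidean gradient and Laplacian of $\Sigma_t$. Let $\chi=\sn n$ be its second fundamental form, regarded as a symmetric $3\times3$ matrix, and let $H=\tr\chi$. Along $\Sigma$ put
\[
L=\T+c\,n\cdot\nabla,\qquad \Lb=\T-c\,n\cdot\nabla .
\]
In the coordinates $(t,\theta)$ the field $L$ is $\p_t$. By \eqref{euler} and \eqref{rays},
\begin{equation}\label{LUn}
L(U,n)=\cO(\p U).
\end{equation}

\subsection{Energy estimates on a cone}
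In this subsection the cone is regular up to time $t_1$, and $\Sigma$ denotes its part with $t\le t_1$. Integrating $\p_r(h^2)$ and $\p_rh$ outward along the radial lines in \eqref{graph}, and using Cauchy--Schwarz, we get
\begin{equation}\label{trace}
\|h\|_{L^2(\Sigma_t)}^2\lesssim\|h\|_{L^2}\|\p h\|_{L^2},\qquad
\int_{\Sph}|h(X(t,\theta))|\,d\theta\lesssim(t-t_*)^{-1/2}\|\p h\|_{L^2}.
\end{equation}
Next integrate \eqref{id1} and \eqref{id2} over the inside of the cone. The surface $\Sigma_t$ moves with normal speed $v\cdot n+c$. So the boundary terms on $\Sigma$ are $cf^2$ and $c\,\mathsf e+c^2\,\T f\,(n\cdot\nabla f)=\frac c2(|Lf|^2+c^2|\sn f|^2)$. This gives
\begin{align}
\|f\|_{L^2(\Sigma)}&\lesssim\|f\|_{L^\infty L^2}+\|\T f\|_{L^1L^2},\label{flux1}\\
\|Lf,\sn f\|_{L^2(\Sigma)}&\lesssim\|df\|_{L^\infty L^2}+\|\square_gf\|_{L^1L^2}.\label{flux2}
\end{align}

\begin{lemma}\label{lem:flux}
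We have $\|\sn\p U\|_{L^q(\Sigma)}+\|Y\|_{L^q(\Sigma)}+\|\p Y\|_{L^q(\Sigma)}\lesssim1$.
\end{lemma}
\begin{proof}
Let $h_j$ be any of $\sn\p\Delta_jU$, $\Delta_jY$, $\Delta_j\p Y$. Bernstein's inequality gives $|h_j|\lesssim2^{j(3/2-\delta_0)}$. We claim that $\|h_j\|_{L^2(\Sigma)}\lesssim2^{-j\delta_0}$. By interpolation and the choice of $q$ in \eqref{exps}, the norms $\|h_j\|_{L^q(\Sigma)}$ are then summable.

To prove the claim we may assume $j\ge1$. As $g^{00}$ is constant, we have schematically
\[
\square_g\p\Delta_jU=\p\Delta_j\square_gU-[\p\Delta_j,g]\,\p dU .
\]
This is $O(2^{-j\delta_0})$ in $L^1L^2$, by \eqref{gbounds}, \eqref{boxU} and Lemma~\ref{lem:comm}(2) with $m=s_0-1<1+\sigma$. So \eqref{flux2} proves the claim for $\sn\p\Delta_jU$. For $\Delta_jY$ use \eqref{trace}. For $\Delta_j\p Y=W_j-\cR\Delta_jE$, apply \eqref{flux1} to the first term and \eqref{trace} to the second, and use Theorem~\ref{thm:w}.
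\end{proof}

\subsection{The mean curvature}
\begin{lemma}\label{lem:H}
On a regular cone, every $C^2$ function $f$ of $(t,x)$ satisfies
\begin{equation}\label{nullbox}
\square_gf=-L\Lb f+c^2\sD f+c^2H\,n\cdot\nabla f+L(v-cn)\cdot\nabla f .
\end{equation}
Moreover, with $\zeta=c^{-2}(\Lb c+n\cdot\Lb v)=\cO(\p U)$,
\begin{equation}\label{ray}
L(H+\zeta)=-c|\chi|^2+\cO(\chi*\p U,\ \p U*\p U,\ Y).
\end{equation}
\end{lemma}
\begin{proof}
We have $\square_gf=-L^\alpha\Lb^\beta\p_\alpha\p_\beta f+c^2\Pi^{ik}\p_i\p_kf$. Formula \eqref{nullbox} follows from
\[
L\Lb f=L^\alpha\Lb^\beta\p_\alpha\p_\beta f+L(v-cn)\cdot\nabla f,\qquad \Pi^{ik}\p_i\p_kf=\sD f+H\,n\cdot\nabla f .
\]
Take local coordinates $\theta^a$ on $\Sph$ and let $h_{ab}=\p_aX\cdot\p_bX$, so that $H=h^{ab}\p_aX\cdot\p_bn$. Differentiating in $t$ and using \eqref{rays}, we find
\begin{align*}
LH&=-\chi^{ab}\,\p_a(v+cn)\cdot\p_bX+h^{ab}\p_aX\cdot\p_b(Ln)\\
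&=-c|\chi|^2-2\chi^{ab}\p_av\cdot\p_bX-\sD c-n\cdot\sD v .
\end{align*}
Now apply \eqref{nullbox} to $c$ and to the components of $v$. By Lemma~\ref{lem:wave} and \eqref{LUn},
\[
\sD c+n\cdot\sD v=L\zeta+\cO(\chi*\p U,\ \p U*\p U,\ Y).\qedhere
\]
\end{proof}

\subsection{The proof of Proposition~\ref{prop:cone}}\label{sub:cone}
Every cone is regular for a short time. Suppose it is regular up to time $t_1$. We prove \eqref{round} on $[t_*,t_1]$, together with $\|\widehat X-\theta\|_{C^1}\lesssim T^{1/2}$. For small $T_*$ the proposition then follows by continuity.

We pass to the coordinates $t-t_*$ and $(x-x_*-(t-t_*)v_*)/c_*$, and replace $v,c$ by $(v-v_*)/c_*$, $c/c_*$. This preserves the form of $\T$, $\square_g$, \eqref{rays}, \eqref{LUn} and Lemma~\ref{lem:H}. It changes the bounds above only by constant factors. So we may assume that the vertex is the origin, $v_*=0$ and $c_*=1$.

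Write $\|\cdot\|_{m,q}$ for the norm of $W^{m,q}(\Sph)$. Functions on $\Sigma_t$ are regarded as functions of $\theta$, except that $w$ is a function of $y$. For $m=1$ the two variables give equivalent norms. Since $q>2$, the space $W^{1,q}(\Sph)$ is an algebra contained in $L^\infty$, and it is stable under composition with smooth functions. Put
\[
\cA h(t)=\frac1t\int_0^th,\qquad b=\|\p U\|_{1,q}+t\|Y\|_{1,q},\qquad a=b+\cA b+t^{-1}\|w\|_{3,q}.
\]
The function $a$ is bounded on $(0,t_1]$, because $U$ and $w$ are smooth and $w(0,\cdot)=0$. By Hardy's inequality, $\cA$ is bounded on $L^2(0,t_1)$. Scaling gives
\[
b\lesssim\beta+t^{1-2/q}\|\sn\p U,Y,\p Y\|_{L^q(\Sigma_t)} .
\]
So Lemma~\ref{lem:flux} shows that $\|b\|_{L^2}\lesssim1$, and hence $t\,\cA b\lesssim T^{1/2}$. Our aim is $\|a\|_{L^2}\lesssim1$.

\textbf{Step 1: lower order bounds.}
By \eqref{LUn}, $\|L(U,n)\|_{1,q}\lesssim b\,(1+\|(U,n)\|_{1,q})$. Gronwall's inequality gives $\|(U,n)\|_{1,q}\lesssim1$. So the coefficients in every $\cO(\cdot)$ are bounded in $W^{1,q}$. Integrating \eqref{LUn}, and then $\p_tX=v+cn$, we obtain
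\begin{equation}\label{low}
\|v\|_{1,q}+\|c-1\|_{1,q}+\|n-\theta\|_{1,q}+\|\widehat X-\theta\|_{1,q}\lesssim t\,\cA b .
\end{equation}
Let $D$ be the covariant derivative of the round sphere. The normal of the graph \eqref{graph} is
\begin{equation}\label{normal}
n=(y-Dw)/\sqrt{1+|Dw|^2}.
\end{equation}
Thus $w=\log|\widehat X|$ and $Dw=y-n/(n\cdot y)$ are smooth functions of $(\widehat X,n)$ that vanish when $\widehat X=n=\theta$. Therefore
\begin{equation}\label{w2q}
\|w\|_{2,q}\lesssim t\,\cA b\lesssim T^{1/2}.
\end{equation}

\textbf{Step 2: the elliptic estimate.}
Let $\chi^\circ=\chi-\Pi/t$, so that $\tr\chi^\circ=H-2/t$. For $\xi$ tangent to $\Sph$ at $y$, the matrix $\chi$ maps $te^w(\xi+(D_\xi w)y)$ to the derivative of $n$ in the direction $\xi$. Also $\chi n=0$. Differentiating \eqref{normal}, we find
\[
t\chi^\circ=-D^2w+\Phi_0(y,w,Dw)+\Phi_1(y,w,Dw)D^2w ,
\]
with smooth $\Phi_i$ satisfying $\Phi_i(y,0,0)=0$. Hence
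\[
\|t\chi^\circ+D^2w\|_{1,q}\lesssim\|w\|_{2,q}(1+\|w\|_{3,q}).
\]
Take the trace and use the elliptic estimate $\|w\|_{3,q}\lesssim\|\Delta_{\Sph}w\|_{1,q}+\|w\|_{0,q}$. By \eqref{w2q}, the term $\|w\|_{2,q}\|w\|_{3,q}$ can be absorbed, and we get
\begin{equation}\label{ell}
\|\chi^\circ\|_{1,q}\lesssim t^{-1}\|w\|_{3,q}\lesssim\|H-2/t\|_{1,q}+\cA b .
\end{equation}

\textbf{Step 3: the transport estimate.}
Let $z=H-2/t+\zeta$. Insert $|\chi|^2=2t^{-2}+2t^{-1}\tr\chi^\circ+|\chi^\circ|^2$ into \eqref{ray}. This gives
\[
Lz+\frac2tz=\frac2t\zeta+(1-c)\Big(\frac2{t^2}+\frac2t\tr\chi^\circ\Big)-c|\chi^\circ|^2+\cO(\chi*\p U,\ \p U*\p U,\ Y).
\]
By \eqref{low} and \eqref{ell}, the right side has $W^{1,q}$ norm $\lesssim t^{-1}(b+\cA b)+a^2$. Multiply by $t^2$ and integrate from the vertex, where $t^2z$ vanishes:
\[
\|z(t)\|_{1,q}\lesssim\cA(b+\cA b)(t)+\int_0^ta^2 .
\]
By \eqref{ell} we have $a\lesssim\|z\|_{1,q}+b+\cA b$. So Hardy's inequality yields
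\[
\|a\|_{L^2(0,t)}\le C+CT^{1/2}\|a\|_{L^2(0,t)}^2,\qquad 0<t\le t_1 .
\]
If $4C^2T_*^{1/2}<1$, continuity in $t$ forces $\|a\|_{L^2(0,t_1)}\le2C$. We have proved
\begin{equation}\label{abound}
\|\p U\|_{1,q}+\|\chi^\circ\|_{1,q}+t^{-1}\|c-1\|_{1,q}+t^{-1}\|w\|_{3,q}\lesssim a,\qquad \|a\|_{L^2}\lesssim1 .
\end{equation}
This contains \eqref{round}, because $W^{3,q}(\Sph)\subset C^2(\Sph)$.

\textbf{Step 4: the cone stays regular.}
By \eqref{rays}, the vector $\xi=\p_\theta\widehat X=t^{-1}\p_\theta X$ satisfies
\[
\p_t\xi=\xi\cdot\nabla v+(\xi\cdot\nabla c)\,n+c\,\chi^\circ\xi+t^{-1}(c-1)\xi .
\]
So $|\p_t\xi|\lesssim a|\xi|$. With \eqref{low}, this gives $\|\widehat X-\theta\|_{C^1}\lesssim\int_0^ta\lesssim T^{1/2}$. \qed

\section{Strichartz estimates for solutions}\label{sec:str}

For $\lambda\ge1$ put
\[
\|h\|_\lambda^2=\|h\|_{L^2}^2+\lambda^{-2}\|\p h\|_{L^2}^2 .
\]
If $\square_gf=0$, then $\square_g\p f=-(\p g)\,\p df$. So \eqref{basic} and Gronwall's inequality give
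\begin{equation}\label{lamen}
\sup_t\|df(t)\|_\lambda\lesssim\|df(t_0)\|_\lambda .
\end{equation}
All the dispersion we need is contained in the next statement.

\begin{proposition}\label{prop:key}
There is $N\lesssim1$ such that, for $\lambda\ge1$ and $t_0\in[0,T]$, smooth solutions of $\square_gf=0$ satisfy
\[
\|f\|_{L^2L^\infty}\lesssim\log^N(2+\lambda)\,\|df(t_0)\|_\lambda .
\]
\end{proposition}

We prove it in Section~\ref{sec:means}. Here we deduce Proposition~\ref{prop:boot} from it.

\begin{lemma}\label{lem:dyadic}
Let $f$ be smooth and $\epsilon>0$. On every subinterval of $[0,T]$ containing $t_0$,
\[
\|S_jdf\|_{L^2L^\infty}\lesssim2^{(1+\epsilon)j}\big(\|df(t_0)\|_{L^2}+\|\square_gf\|_{L^1L^2}\big).
\]
\end{lemma}
\begin{proof}
By \eqref{duhamel} we may assume that $\square_gf=0$ on $[0,T]$. Let $\lambda=2^j$, $u=S_jf$ and $F=\square_gu=-[S_j,g]\,\p df$. By Lemma~\ref{lem:comm}(1) and \eqref{basic}, $\|F\|_\lambda\lesssim\beta\|df(t_0)\|_{L^2}$. So Proposition~\ref{prop:key} and \eqref{duhamel} give
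\begin{equation}\label{Sj}
\|S_jf\|_{L^2L^\infty}\lesssim\lambda^\epsilon\|df(t_0)\|_{L^2}.
\end{equation}
Bernstein's inequality now bounds $S_j\p f$. For the time derivative, set
\[
u_1=\p_tu,\qquad u_2=\p_t^2u+F=-2v\cdot\nabla\p_tu+g^{ik}\p_i\p_ku .
\]
This pair solves \eqref{system} with $F_1=-F$ and $F_2=2v\cdot\nabla F+(\p_tg)\,\p du$. Its data in $\dot H^1\times L^2$ and its source in $L^1(\dot H^1\times L^2)$ have norm $\lesssim\lambda\|df(t_0)\|_{L^2}$. Since $u_1=S_{j+1}u_1$, the bound for $S_j\p_tf$ follows by applying \eqref{Sj} to the homogeneous solutions in \eqref{duhamel}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:boot} by Proposition~\ref{prop:key}]
\textbf{Step 1: the linear estimate.}
Let $f$ be a smooth solution of $\square_gf=0$, let $1\le r<s+1$, and let $0<\epsilon<s-2$. On an interval $I\ni t_0$ consider the finite quantity
\[
Q=\|df(t_0)\|_{H^{r-1}}+\|\square_g\Delta_jf\|_{\ell^2_{r-1}L^1L^2}.
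\]
Applying \eqref{basic} and Lemma~\ref{lem:dyadic} to $\Delta_jf=S_{j+1}\Delta_jf$, we get
\begin{equation}\label{Q}
\|df\|_{L^\infty H^{r-1}}\lesssim Q,\qquad \|\Delta_jdf\|_{L^2L^\infty}\lesssim2^{j(2-r+\epsilon)}Q .
\end{equation}
We estimate $\square_g\Delta_jf=-[\Delta_j,g]\,\p df$ by Lemma~\ref{lem:comm}(2) with $m=r-1$. By \eqref{gbounds} and \eqref{Q}, the first term in that lemma contributes at most $C|I|^{1/2}Q$. For the second,
\begin{align*}
2^{j(r-1)}\|\widetilde\Delta_jg\,S_{j-5}\p df\|_{L^1L^2}
&\lesssim|I|^{1/2}Q\,2^{j(r-1-s)}\sum_{i\le j}2^{i(3-r+\epsilon)}\\
&\lesssim|I|^{1/2}Q\,(j+1)\big(2^{j(r-1-s)}+2^{j(2+\epsilon-s)}\big),
\end{align*}
which is summable in $j$. Thus $Q\lesssim\|df(t_0)\|_{H^{r-1}}+|I|^{1/2}Q$. The last term is absorbed when $|I|$ is below a fixed constant, and boundedly many such intervals cover $[0,T]$. The $L^2$ norm of $f$ is bounded by integrating $\p_tf$. As $\epsilon$ is arbitrarily small, \eqref{Q} now gives \eqref{Hr}.

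\textbf{Step 2: the bound for $\beta$.}
Use \eqref{Hr} with $r=s$, together with \eqref{duhamel} and \eqref{boxU}. This gives $\|d\lr\|_{L^2C^{\sigma'}}\lesssim1$. Hence $\dv v=-\p_t\lr-v\cdot\nabla\lr$ is bounded in $L^2C^{\sigma'}$. So is $\curl v$, because $H^{s_0}\subset C^{\sigma'}$. For $j\ge1$ we have
\[
\|\Delta_j\p v\|_{L^\infty}\lesssim\|\Delta_j\dv v\|_{L^\infty}+\|\Delta_j\curl v\|_{L^\infty},
\]
and $\Delta_0\p v$ is bounded. Therefore $\|\p U\|_{L^2C^{\sigma'}}\lesssim1$. On the other hand, $\|\p U\|_{L^2C^{-1/2}}\lesssim T^{1/2}$ by Theorem~\ref{thm:U}. Since $-\frac12<\sigma<\sigma'$, interpolation bounds $\|\beta\|_{L^2}$ by a constant times a positive power of $T$. This is at most $\frac12$ for small $T_*$.
\end{proof}

\section{Spherical means: proof of Proposition~\ref{prop:key}}\label{sec:means}

\subsection{Kirchhoff's formula}
\begin{lemma}\label{lem:kirch}
Let $\Sigma$ be the cone with vertex $(t_*,x_*)$, and let $t_*<\tau\le T$. There is a function $A\simeq1$ on $\Sigma_\tau$ such that every smooth solution of $\square_gf=0$ satisfies
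\[
\Big|f(t_*,x_*)+\frac1{\tau-t_*}\int_{\Sigma_\tau}A\,\Lb f\,dS\Big|\lesssim(\tau-t_*)^{-1/2}\|df(\tau)\|_{L^2}.
\]
\end{lemma}
\begin{proof}
We use the normalization and the notation of Section~\ref{sub:cone}. Insert $2c\,n\cdot\nabla f=Lf-\Lb f$ into \eqref{nullbox}. This gives
\[
L\Lb f+\kappa\Lb f=\kappa Lf+c^2\sD f+\cO(\p U)\cdot\sn f,\qquad \kappa=\frac{cH}2+\frac{n\cdot L(v-cn)}{2c}.
\]
By \eqref{abound}, $\|\kappa-1/t\|_{1,q}\lesssim a$. Let $m=t\exp\int_0^t(\kappa-1/t')\,dt'$, where the integral is taken along the rays. Then $Lm=\kappa m$, and so
\begin{equation}\label{KS}
L(m\Lb f-f)=(m\kappa-1)Lf+m\,\cO(\p U)\cdot\sn f+mc^2\sD f .
\end{equation}
Write $dS=J\,d\theta$. Then $J/t^2\to1$ at the vertex, and $L\log J=cH+\cO(\p U)$. By \eqref{low} and \eqref{abound},
\[
\|\log(m/t)\|_{1,q}+\|\log(J/t^2)\|_{1,q}+\|\log c\|_{1,q}\lesssim t\,\cA a\lesssim1 .
\]
It follows that $m\simeq t$, $J\simeq t^2$ and $|m\kappa-1|\lesssim t(a+\cA a)$. It also follows that $\phi=tmc^2/J$ satisfies $\|\sn\phi\|_{L^2(\Sigma_t)}\simeq\|\p_\theta\phi\|_{L^2(\Sph)}\lesssim t\,\cA a$.

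Integrate \eqref{KS} in $\theta$. The first two terms on the right contribute at most $C(a+\cA a)\|Lf,\sn f\|_{L^2(\Sigma_t)}$. So does the third, because
\[
\int_{\Sph}mc^2\sD f\,d\theta=\frac1t\int_{\Sigma_t}\phi\,\sD f\,dS=-\frac1t\int_{\Sigma_t}\sn\phi\cdot\sn f\,dS .
\]
Now integrate over $0<t<\tau$. By Cauchy--Schwarz, Hardy's inequality, \eqref{flux2} and \eqref{basic},
\[
\Big|4\pi f(0,0)+\int_{\Sph}(m\Lb f-f)\big|_{t=\tau}\,d\theta\Big|\lesssim\|a\|_{L^2}\|Lf,\sn f\|_{L^2(\Sigma)}\lesssim\|df(\tau)\|_{L^2}.
\]
The integral of $f$ is bounded by \eqref{trace}. The lemma follows with $A=\tau m/(4\pi J)$.
\end{proof}

\subsection{The overlap of two nearly round spheres}
The kernel of $(1-\lambda^{-2}\Delta)^{-1}$ is the positive function
\[
\cG_\lambda(x)=\frac{\lambda^2e^{-\lambda|x|}}{4\pi|x|}.
\]

\begin{lemma}\label{lem:overlap}
For $i=1,2$ let $\Gamma_i=\{x_i+R_ie^{w_i(y)}y:y\in\Sph\}$, where $R_i\simeq1$, $R_1\ne R_2$ and $|x_1-x_2|\lesssim1$. Suppose that $\|w_i\|_{C^2}\le\varepsilon_1|R_1-R_2|$, with $\varepsilon_1$ a sufficiently small constant. Then, for all $\lambda>0$,
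\[
\int_{\Gamma_1}\int_{\Gamma_2}\cG_\lambda(x-x')\,dS(x')\,dS(x)\lesssim|R_1-R_2|^{-1}.
\]
\end{lemma}
\begin{proof}
A ball of radius $r$ meets $\Gamma_2$ in area $O(r^2)$. Summing over dyadic $r$, we see that the inner integral is $\lesssim\lambda e^{-\lambda\dist(x,\Gamma_2)/2}$. With $\varrho=|R_1-R_2|$, it therefore suffices to prove
\begin{equation}\label{sublevel}
\big|\{x\in\Gamma_1:\dist(x,\Gamma_2)\le\delta\}\big|\lesssim\delta/\varrho,\qquad\delta>0 .
\end{equation}
We may assume that $\delta/\varrho$ is small and that $x_2=0$. Let $\psi$ be a smooth cutoff that vanishes near $0$ and equals $1$ for $|x|\ge R_2/2$. The function
\[
\Psi(x)=|x|^2-R_2^2\exp\big(2\psi(x)w_2(x/|x|)\big)
\]
vanishes on $\Gamma_2$, so it is $O(\delta)$ on the set in \eqref{sublevel}. Its restriction to $\Gamma_1$ is
\[
F(y):=\Psi(x_1+R_1e^{w_1(y)}y)=\kappa_0+2R_1x_1\cdot y+e(y),
\]
where $\kappa_0=|x_1|^2+R_1^2-R_2^2$ and $\|e\|_{C^2}\lesssim\varepsilon_1\varrho$. Note that $\varrho\lesssim|\kappa_0|+|x_1|$. If $4R_1|x_1|\le|\kappa_0|$, then $|F|\gtrsim\varrho$ and the set is empty.

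Otherwise $|x_1|\gtrsim\varrho$. After a rotation, $\widetilde F=F/(2R_1|x_1|)$ is within $O(\varepsilon_1)$ in $C^2$ of a constant plus the height function $y_3$. It remains to show that $|\{|\widetilde F|\le\delta'\}|\lesssim\delta'$ for all $\delta'>0$. Outside two fixed polar caps this is clear, since the derivative of $\widetilde F$ along the meridians is bounded below. On a cap use the coordinates $(y_1,y_2)$. There one of $\pm\widetilde F$ is uniformly convex and has a critical point. In polar coordinates $(r,\vartheta)$ about that point, $|\p_r\widetilde F|\ge r/2$. Hence $\int\mathbf 1_{\{|\widetilde F|\le\delta'\}}\,r\,dr\le4\delta'$ for each $\vartheta$.
\end{proof}

\subsection{Induction on scales}
We now prove Proposition~\ref{prop:key}. Fix $\lambda\ge1$ and a step function $x:[0,T]\to\R^3$. No constant below depends on either. For $0\le\alpha\in L^2(0,T)$ put
\[
\Lambda(\alpha)=\sup\Big|\int_0^T\alpha(t)f(t,x(t))\,dt\Big| ,
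\]
where the supremum is over real smooth solutions of $\square_gf=0$ with $\sup_t\|df(t)\|_\lambda\le1$. Let $K(\ell)$ be the least constant such that $\Lambda(\alpha)\le K(\ell)\|\alpha\|_{L^2}$ whenever $\alpha\ge0$ is supported in an interval of length at most $\ell$. By \eqref{agmon},
\begin{equation}\label{base}
K(\ell)\lesssim(\lambda\ell)^{1/2}.
\end{equation}
We claim that
\begin{equation}\label{rec}
K(\ell)\lesssim K(\ell^{5/4})+\log^{1/2}(1/\ell),\qquad 0<\ell\le T/5 .
\end{equation}
Granting this, start from $\ell=T/5\le\frac15$ and iterate until $\ell\le1/\lambda$, where \eqref{base} applies. This takes $O(1+\log\log(2+\lambda))$ steps, and each step costs a constant factor. So $K(T/5)\lesssim\log^N(2+\lambda)$. Divide $[0,T]$ into five intervals and use duality and \eqref{lamen}. We obtain
\[
\|f(t,x(t))\|_{L^2(0,T)}\lesssim\log^N(2+\lambda)\|df(t_0)\|_\lambda .
\]
The supremum of the left side over all step functions is $\|f\|_{L^2L^\infty}$, so the proposition follows.

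It remains to prove \eqref{rec}. Let $\alpha\ge0$ be supported in an interval $I=[t_1,t_1+\ell]\subset[0,T]$, with $\|\alpha\|_{L^2}=1$. On one side of $I$ there is room of length $2\ell$ in $[0,T]$. By Theorems~\ref{thm:U} and \ref{thm:w}, the reversed solution $(\lr,-v)(T-t)$ also lies in $\cH(T)$, with $M_0$ replaced by a constant depending on $M_0$. So we may assume that $I'=[t_1+2\ell,t_1+3\ell]\subset[0,T]$.

\textbf{Step 1: choice of a time slice.}
For $t\in I$, let $\Sigma^t$ be the cone with vertex $(t,x(t))$, and let $w^t$ be its graph function in \eqref{graph}. By \eqref{round},
\[
\frac1\ell\int_{I'}\int_I\alpha(t)^2\|w^t(\tau)\|_{C^2}^2\,dt\,d\tau\le C\ell .
\]
Fix $\tau\in I'$ for which the inner integral is at most $C\ell$. Call $t\in I$ \emph{good} if $\|w^t(\tau)\|_{C^2}^2\le4C\ell$, and let $\alpha'$ be the restriction of $\alpha$ to the good times. Chebyshev's inequality gives $\|\alpha-\alpha'\|_{L^2}\le\frac12$. Hence
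\begin{equation}\label{goodbad}
\Lambda(\alpha)\le\tfrac12K(\ell)+\Lambda(\alpha').
\end{equation}

\textbf{Step 2: passage to positive measures.}
Let $\mu_t$ be $\ell^{-1}$ times the surface measure of $\Sigma^t_\tau$. For $0\le\varphi\in L^2(I)$ put $\mu[\varphi]=\int_I\varphi(t)\mu_t\,dt$. These measures lie in $H^{-1}$ by \eqref{trace}. The norm $\|\cdot\|_*$ dual to $\|\cdot\|_\lambda$ comes from the inner product
\[
\langle\mu,\mu'\rangle_*=\iint\cG_\lambda(x-x')\,d\mu(x)\,d\mu'(x').
\]
We claim that
\begin{equation}\label{twosided}
\Lambda(\varphi)\lesssim\|\mu[\varphi]\|_*+\|\varphi\|_{L^2},\qquad
\|\mu[\varphi]\|_*\lesssim\Lambda(\varphi)+\|\varphi\|_{L^2}.
\end{equation}
To see this, multiply the formula of Lemma~\ref{lem:kirch} by $\varphi(t)$ and integrate over $I$. Since $\tau-t\simeq\ell$ and $\|\varphi\|_{L^1}\le\ell^{1/2}\|\varphi\|_{L^2}$, the total error is $O(\|\varphi\|_{L^2}\|df(\tau)\|_{L^2})$. The main term is at most a constant times
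\[
\int|df(\tau)|\,d\mu[\varphi]\le\|df(\tau)\|_\lambda\,\|\mu[\varphi]\|_* .
\]
This proves the first inequality. For the second, take $0\le h\in C_c^\infty(\R^3)$ and let $f$ be the solution with $(f,\p_tf)(\tau)=(0,h)$. Then $\Lb f=h$ on every $\Sigma^t_\tau$. Since $A\simeq1$, the formula and \eqref{lamen} give
\[
\int h\,d\mu[\varphi]\lesssim\big(\Lambda(\varphi)+\|\varphi\|_{L^2}\big)\|h\|_\lambda .
\]
Let $h$ tend in $H^1$ to the nonnegative function $\cG_\lambda*\mu[\varphi]$. Then the left side tends to $\|\mu[\varphi]\|_*^2$ and $\|h\|_\lambda$ tends to $\|\mu[\varphi]\|_*$. This proves \eqref{twosided}.

\textbf{Step 3: separated vertices.}
We show that
\begin{equation}\label{kernel}
\langle\mu_t,\mu_{t'}\rangle_*\lesssim|t-t'|^{-1}\qquad\text{if $t,t'$ are good and }|t-t'|\ge\ell^{5/4}.
\end{equation}
Suppose first that the two surfaces are at distance at least $\ell$. Since $\cG_\lambda(x)\lesssim|x|^{-3}$ and each measure has mass $O(\ell)$, the left side is $\lesssim\ell^{-1}\le|t-t'|^{-1}$.

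Otherwise $|x(t)-x(t')|\lesssim\ell$. The function $c$ is H\"older continuous of order $\frac12$, in $x$ by the $H^2$ bound and in $t$ by \eqref{BA}. So its values at the two vertices differ by $O(\ell^{1/2})$. For small $T_*$, the radii $R_t=c(t,x(t))(\tau-t)$ in \eqref{graph} therefore satisfy
\[
|R_t-R_{t'}|\ge c(t,x(t))\,|t-t'|-C\ell^{3/2}\gtrsim|t-t'| .
\]
Dilate space by the factor $1/\ell$. The radii become $\simeq1$ and differ by $\gtrsim\ell^{1/4}$, while the graph functions are $O(\ell^{1/2})$ in $C^2$. So for small $T_*$, Lemma~\ref{lem:overlap} applies with $\lambda\ell$ in place of $\lambda$. As $\cG_\lambda(\ell x)=\ell^{-3}\cG_{\lambda\ell}(x)$, it gives $\langle\mu_t,\mu_{t'}\rangle_*\lesssim|R_t-R_{t'}|^{-1}$. This proves \eqref{kernel}.

\textbf{Step 4: conclusion.}
Cut $I$ into consecutive intervals $I_i$ of length $\ell^{5/4}$, the last one possibly shorter, and let $\alpha_i=\alpha'\mathbf 1_{I_i}$. Expand $\|\sum_i\mu[\alpha_i]\|_*^2$. Use Cauchy--Schwarz for equal or adjacent indices, and \eqref{kernel} for the others:
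\[
\|\mu[\alpha']\|_*^2\le3\sum_i\|\mu[\alpha_i]\|_*^2+C\iint_{\ell^{5/4}\le|t-t'|\le\ell}\frac{\alpha(t)\alpha(t')}{|t-t'|}\,dt\,dt' .
\]
The double integral is $O(\log(1/\ell))$ by Young's inequality. The second inequality in \eqref{twosided} gives $\|\mu[\alpha_i]\|_*\lesssim(K(\ell^{5/4})+1)\|\alpha_i\|_{L^2}$. The first inequality in \eqref{twosided} and \eqref{goodbad} now yield
\[
\Lambda(\alpha)\le\tfrac12K(\ell)+C\big(K(\ell^{5/4})+\log^{1/2}(1/\ell)\big).
\]
Take the supremum over $\alpha$. Since $K(\ell)$ is finite by \eqref{base}, we obtain \eqref{rec}. This proves Proposition~\ref{prop:key}, and with it Theorem~\ref{main}. \qed

\end{document}
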